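\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,url}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\Aut}{Aut}
\def\bbC{{\mathbb C}}
\def\bbF{{\mathbb F}}
\def\bbP{{\mathbb P}}
\def\bbQ{{\mathbb Q}}
\def\bbR{{\mathbb R}}
\def\bbZ{{\mathbb Z}}
\def\cO{{\mathcal O}}
\def\cU{{\mathcal U}}
\def\cN{{\mathcal N}}
\def\fm{{\mathfrak m}}
\def\fp{{\mathfrak p}}

\title[LINEAR RELATIONS OVER HILBERTIAN FIELDS]{LINEAR RELATIONS AMONG GALOIS CONJUGATES OVER ARBITRARY HILBERTIAN FIELDS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Abstract}
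For every Hilbertian field $K$, we determine which $(a_1,\dots,a_n)\in K^n$ are the coefficients of a relation $\sum a_i\gamma_i=0$ among nonzero Galois conjugates over $K$. This covers all infinite finitely generated fields and all fields $k(t)$. In positive characteristic, Smyth's local conditions are always sufficient, as was shown by Hardt and Yin for $\bbF_q(t)$ and by Ellenberg and Hardt for global function fields. In characteristic zero they are insufficient already over $\bbQ(t)$, even when the archimedean inequalities are strict. We identify the missing conditions, which are triangle inequalities iterated along the complex places of the field of coefficients, and we prove that there is no further obstruction.

\section{Introduction}

A tuple $(a_1,\dots,a_n)\in K^n$ is called a \textit{Smyth tuple} if $\sum a_i\gamma_i=0$ for some nonzero Galois conjugates $\gamma_1,\dots,\gamma_n$ over $K$. An argument of Smyth \cite{Smy86} shows that such a tuple satisfies the following \textit{absolute value criteria}.
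\begin{itemize}
\item[(A)] $|a_j|\le\sum_{l\ne j}|a_l|$ for every $j$ and every archimedean absolute value of $K$.
\item[(N)] $|a_j|\le\max_{l\ne j}|a_l|$ for every $j$ and every nonarchimedean absolute value of $K$.
\end{itemize}

Smyth conjectured in 1986 that these criteria are sufficient over $\bbQ$. Hardt and Yin \cite{HY21} proved that they are sufficient over $\bbF_q(t)$. Ellenberg and Hardt \cite{EH25} then proved Smyth's conjecture, together with its analogue for function fields of curves over finite fields. Over number fields, Speyer \cite{Spe17} found that equality in (A) can create a further obstruction. This led Hardt and Yin to conjecture \cite[Conj.~10.1]{HY21} that a tuple over a number field is a Smyth tuple exactly when it either satisfies (N) and the strict form of (A), or is the tuple of coefficients of a relation among roots of unity.

All of this work concerns global fields. Our main result, Theorem \ref{main}, classifies Smyth tuples over every Hilbertian field, in any characteristic and any transcendence degree. Equivalently, it determines the tuples over an arbitrary field for which $\sum a_iP_i$ is singular for some permutation matrices $P_i$. In positive characteristic the answer is (N) alone. In characteristic zero, transcendental coefficients bring new obstructions. For instance,
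\[
(1,\ t^2,\ t^2,\ (1-t)^2,\ (1-t)^2)
\]
satisfies (N) and the strict form of (A) over $\bbQ(t)$, but is not a Smyth tuple. One must test the triangle inequality at every complex specialization. When equality occurs, some coefficients must be merged and the test repeated to higher order. For algebraic coefficients this process stops at once, and the theorem reduces to the statement conjectured by Hardt and Yin.

Several earlier ideas enter the proof. In positive characteristic we use a finite additive group of solutions, as in \cite{HY21,EH25}. The plan of building an approximate solution from a quadratic form and then correcting it comes from \cite{EH25}. The role of equality in the triangle inequality appears in \cite{Spe17,HY21}. Specializing a transcendental coefficient to rule out a relation in the orbit of a finite group is an idea used by Leader, Russell and Walters \cite{LRW11}. We also use a positivity theorem of Quillen \cite{Qui68} and Catlin--D'Angelo \cite{CD97}.

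Section \ref{prelims} fixes notation. Section \ref{statement} states Theorem \ref{main} and proves that its conditions are necessary. Section \ref{lattices} contains a result about measures on lattices, which we use in Section \ref{local-global} to assemble local solutions into a global one. The local solutions are constructed in Section \ref{proof}, completing the proof. Section \ref{cases} makes the criterion explicit in some special cases and gives examples.

\section{Preliminaries}\label{prelims}

Galois conjugates over $K$ are roots of a common irreducible polynomial over $K$; they need not be distinct. Zero coefficients may be deleted from a tuple, and a single nonzero coefficient is never a Smyth tuple. We therefore fix $n\ge2$ and $a=(a_1,\dots,a_n)\in(K^*)^n$. We write $[n]=\{1,\dots,n\}$ and $x\cdot a=\sum x_ia_i$, and $e_1,\dots,e_n$ for the standard basis.

A \textit{balanced multiset} is a nonempty finite multiset of nonzero solutions of $x\cdot a=0$ for which the multiset of $i$th coordinates does not depend on $i$.

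In characteristic $p$, put $E=\bbF_p(a_1,\dots,a_n)$. In characteristic zero, put $E=\bbQ(\mu_\infty,a_1,\dots,a_n)\subset\overline K$, where $\mu_\infty$ is the group of all roots of unity. Let $a^\perp=\{x\in E^n:x\cdot a=0\}$.

We count $E$ among the valuation rings of $E$. If $\cO$ is a valuation ring, $\fm_\cO$ is its maximal ideal, and $F\cO$ is the $\cO$-module generated by the elements of a finite set or tuple $F$ in $E$. These modules are principal and totally ordered by inclusion. Recall that $\cO\subset\cO'$ if and only if $\fm_{\cO'}\subset\fm_\cO$. We will use Chevalley's extension theorem \cite[Ch.~VII, \S3]{Lan02}: a homomorphism from a subring of $E$ to an algebraically closed field extends to a homomorphism on some valuation ring $\cO$, with kernel $\fm_\cO$.

In characteristic zero, a \textit{complex place} $z$ of $E$ is a valuation ring $\cO_z$ together with a homomorphism $\cO_z\to\bbC$, $f\mapsto f(z)$, whose kernel is the maximal ideal $\fm_z$. Embeddings $E\to\bbC$ are included. Every complex place restricts to an embedding of $\bbQ(\mu_\infty)$. Setting $f(z)=\infty$ for $f\notin\cO_z$ identifies the set of complex places with a subset of $\prod_{f\in E}\bbP^1(\bbC)$. This subset is defined by closed conditions, namely that $z$ respect $0$, $1$ and inverses, as well as sums and products of elements with finite values. So the complex places form a compact space.

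The \textit{value at $z$} of a nonzero tuple $F$ is the point of complex projective space obtained by dividing $F$ by a generator of $F\cO_z$ and evaluating. It depends continuously on $z$.

\begin{lemma}\label{valuations}
If $a$ satisfies \textup{(N)}, then for every valuation ring $\cO$ of $E$ and every $j$, there is an $l\ne j$ with $a_j/a_l\in\cO$.
\end{lemma}
\begin{proof}
Otherwise the nonzero elements $a_l/a_j$ $(l\neq j)$ lie in a common prime ideal of the ring they generate. The localization at this prime is a Noetherian local domain that is not a field, so it is dominated by a discrete valuation ring of its fraction field. The corresponding absolute value extends to $K$ and violates (N).
\end{proof}

\section{Smyth's Conjecture over a General Field}\label{statement}

The link with Galois theory is the following result of Smyth \cite[Thm.~2]{Smy86}, in the form given in \cite[Prop.~4.1]{HY21}. Its hypothesis on $S_d$-extensions holds for every Hilbertian field.

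\begin{prop}\label{equiv}
Over any field $K$, conditions \textup{(1)} and \textup{(2)} below are equivalent. If $K$ has a Galois extension with group $S_d$ for every $d$, they are also equivalent to \textup{(3)}.
\begin{enumerate}
\item There is a balanced multiset for $a$ in $K^n$.
\item The matrix $\sum a_iP_i$ is singular for some permutation matrices $P_i$.
\item $a$ is a Smyth tuple.
\end{enumerate}
\end{prop}
\begin{proof}
List a balanced multiset as the rows of a matrix. Its columns have the form $P_1v,\dots,P_nv$ with $v\neq0$ and $\sum a_iP_iv=0$. This construction can be reversed, after deleting zero rows, so (1) and (2) are equivalent.

Given (3), write $\gamma_i=g_i\gamma$ with $g_i\in G=\Aut(L/K)$, where $L/K$ is finite and normal. Choose a $K$-linear $\phi\colon L\to K$ with $\phi(\gamma)\ne0$. The function $v(g)=\phi(g\gamma)$ on $G$ satisfies $\sum a_iv(gg_i)=0$, which gives (2). Given (2) with matrices of size $d$, let $L$ be an $S_d$-extension. By the normal basis theorem, the permutation module $K^d$ embeds in $L\cong K[S_d]$. The images of the $P_iv$ give (3).
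\end{proof}

Condition (2) does not depend on the field containing the $a_i$, so we are free to look for balanced multisets over $E$.

We now describe the extra conditions needed in characteristic zero. A \textit{pattern} is a nonzero vector $w\in(\mu_\infty\cup\{0\})^n$. We always write $T$ and $T'$ for the supports of patterns $w$ and $w'$. If $T\ne[n]$, then merging the coefficients indexed by $T$ produces the tuple
\[
J_w=\bigl(w\cdot a,\ (a_l)_{l\notin T}\bigr).
\]
Let $(\beta:(\alpha_l)_{l\notin T})$ be its value at a complex place $z$. We say that $z$ is \textit{strict} for $w$ if $|\beta|<\sum_{l\notin T}|\alpha_l|$. We say that $z$ is \textit{tight} for $w$ if $|\beta|=\sum_{l\notin T}|\alpha_l|$ and, in addition, $w$ extends to a pattern $w'$ with
\[
T'=T\cup\{l:\alpha_l\ne0\}\qquad\text{and}\qquad \beta+\sum_{l\notin T}w'_l(z)\alpha_l=0 .
\]
The pattern $w'$ is then unique, and $T'\supsetneq T$. We call it the \textit{successor} of $w$ at $z$.

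A set $T\subset[n]$ \textit{dominates} at a valuation ring $\cO$ if $a_l/a_i\in\fm_\cO$ for all $i\in T$ and $l\notin T$. Two complex places are \textit{$T$-equivalent} if their valuation rings lie in a common valuation ring at which $T$ dominates.

\begin{definition}\label{admissible}
We define \textit{$w$-admissible} complex places by downward induction on $|T|$. If $T=[n]$, a place is $w$-admissible exactly when $w\cdot a=0$. If $T\ne[n]$, a place $z$ is $w$-admissible when one of the following holds.
\begin{enumerate}
\item $z$ is strict for $w$.
\item $z$ is tight for $w$, with successor $w'$, and every place $T'$-equivalent to $z$ is $w'$-admissible.
\end{enumerate}
We say that $a$ satisfies the \textit{iterated archimedean criteria} if every complex place is $e_j$-admissible for every $j$.
\end{definition}

Since $J_{e_j}$ is a reordering of $a$, the first test in this recursion is the usual triangle inequality. All of these notions are unchanged when $a$ is multiplied by an element of $E^*$.

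\begin{theorem}\label{main}
Let $K$ be a Hilbertian field, or more generally a field with an $S_d$-extension for every $d$. Let $n\ge2$ and $a\in(K^*)^n$.
\begin{enumerate}
\item In positive characteristic, $a$ is a Smyth tuple if and only if it satisfies \textup{(N)}.
\item In characteristic zero, $a$ is a Smyth tuple if and only if it satisfies \textup{(N)} and the iterated archimedean criteria.
\end{enumerate}
Over an arbitrary field $K$, the same conditions are necessary and sufficient for the existence of a balanced multiset.
\end{theorem}

We begin with necessity.

\begin{lemma}\label{necessary}
Suppose that $A=\sum a_iP_i$ is singular for some $d\times d$ permutation matrices $P_i$. Then $a$ satisfies \textup{(N)}, and in characteristic zero it satisfies the iterated archimedean criteria.
\end{lemma}
\begin{proof}
For (N), take sup norms in $a_jP_jv=-\sum_{l\ne j}a_lP_lv$, where $0\neq v\in\ker A$.

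Assume the characteristic is zero. Let $k=\bbQ(\mu_\infty)$, and give $V=k^d$ its standard Hermitian form. Every embedding $k\to\bbC$ respects this form. For a pattern $w$, let $V_w$ be the subspace on which the maps $w_i^{-1}P_i$ $(i\in T)$ all agree, and let $h\colon V_w\to V_w'$ be their common restriction, an isometry onto its image $V'_w$. Each $P_i$ with $i\in T$ maps $V_w^\perp$ onto $(V'_w)^\perp$. Thus, over $E$,
\[
A_T:=\sum_{i\in T}a_iP_i=(w\cdot a)h\oplus D_w,\qquad D_w\colon V_w^\perp\to(V_w')^\perp .
\]
Matrices will be written in bases defined over $k$. Call $w$ \textit{rigid} at $z$ if $D_w$ is invertible and $a_lD_w^{-1}$ has entries in $\fm_z$ for all $l\notin T$. Since $V_{e_j}^\perp=0$, the pattern $e_j$ is rigid everywhere. It is therefore enough to prove that if $w$ is rigid at $z$, then $z$ is $w$-admissible. We use downward induction on $|T|$. If $T=[n]$, then $A=A_T$ is singular and $D_w$ is invertible, so $w\cdot a=0$.

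Let $T\ne[n]$, and scale $a$ so that the $a_l$ with $l\notin T$ generate $\cO_z$. Then $D_w^{-1}\equiv0\pmod{\fm_z}$. If $w\cdot a\notin\cO_z$, then $A_T^{-1}A\equiv1$, which is impossible. So we may put $\beta=(w\cdot a)(z)$ and $\alpha_l=a_l(z)$. The matrix $(1\oplus D_w^{-1})A$ has entries in $\cO_z$, and its value at $z$ is
\begin{equation}\label{block}
\begin{pmatrix}C&*\\0&1\end{pmatrix},\qquad C=\beta h+\sum_{l\notin T}\alpha_l\,\Pi P_l|_{V_w},
\end{equation}
where $\Pi$ is the orthogonal projection onto $V_w'$. Hence $C$ has a nonzero kernel in $V_w\otimes\bbC$. Every unit vector $x\in\ker C$ satisfies
\[
\beta+\sum_{l\notin T}\alpha_l\langle P_lx,hx\rangle=0,
\]
and so $|\beta|\le\sum|\alpha_l|$. We may assume equality. Whenever $\alpha_l\ne0$, we then have $P_lx=\zeta_lhx$ with $\zeta_l=-\beta|\alpha_l|/(|\beta|\alpha_l)$. This $\zeta_l$ is an eigenvalue of $w_i(z)P_i^{-1}P_l$ for $i\in T$, so it is a root of unity. Thus $z$ is tight for $w$, and its successor $w'$ satisfies $\ker C\subset V_{w'}\otimes\bbC$.

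The matrix $(1\oplus D_w^{-1})A_{T'}$ also has the value \eqref{block} at $z$. So if $x\in V_{w'}^\perp\otimes\cO_z$ and $A_{T'}x\equiv0\pmod{\fm_z}$, then $x(z)$ lies in both $\ker C$ and $V_{w'}^\perp\otimes\bbC$, and is zero. It follows that $D_{w'}$ is invertible and that $D_{w'}^{-1}$ has entries in $\cO_z$.

Now let $y$ be $T'$-equivalent to $z$, by way of a valuation ring $\cO$. For $i\in T'\setminus T$ the element $a_i$ is a unit of $\cO_z$, so $a_l\in\fm_\cO$ for all $l\notin T'$. The entries of $a_lD_{w'}^{-1}$ therefore lie in $\fm_\cO\subset\fm_y$. So $w'$ is rigid at $y$, and $y$ is $w'$-admissible by induction.
\end{proof}

\section{Balanced Measures on Lattices}\label{lattices}

This section is independent of the others. A \textit{system} consists of the following data.
\begin{itemize}
\item Finitely many Euclidean spaces $X_i$ and $Y_j$, with subsets $\Lambda_i\subset X_i$ and $M_j\subset Y_j$. These are translates of full lattices $\Lambda_i^0$ and $M_j^0$ on which the inner products take rational values.
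\item For each $j$ and each sign, an index $i=i(j,\pm)$ and a linear map $p=p_j^\pm\colon X_i\to Y_j$ with $p\Lambda_i=M_j$ and $pp^*=1$. Here $p^*$ is the adjoint.
\end{itemize}
For a finitely supported real function $\mu$ on $\bigsqcup\Lambda_i$, define $\partial\mu$ on $\bigsqcup M_j$ by
\[
(\partial\mu)(x)=\sum_{p_j^+\lambda=x}\mu(\lambda)-\sum_{p_j^-\lambda=x}\mu(\lambda)\qquad(x\in M_j).
\]
Let $W$ be the image of $\partial$. We write $\|\cdot\|$ for the $\ell^1$ norm of a function, and $\rad$ for the largest length of a point in its support. A \textit{moderate} function is one of the form $g(r)=\exp(C(\log r)^C)$, for $r\ge3$.

We show that every element of $W$ is the image of a nonnegative function. The bounds are included because the induction requires them.

\begin{prop}\label{lattice}
For each system there are a constant $C$ and a moderate function $g$ with the following property. If $r\ge3$, $d\in W$ and $\rad d\le r$, then $d=\partial\mu$ for some $\mu\ge0$ with $\rad\mu\le Cr$ and $\|\mu\|\le g(r)\|d\|$.
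\end{prop}
\begin{proof}
We use induction on $\max\dim Y_j$. When every $Y_j$ is zero, Step 1 is vacuous and the conclusion of Step 2 holds with $\mu=0$.

\smallskip
\textit{Step 1: Clearing one direction.} Fix a unit vector $\theta\in Y_{j_0}$. We claim that there are $\delta>0$, $c<1$ and a moderate $g$ such that the following holds for large $r$. For $d\in W$ with $\rad d\le r$, there is $\mu\ge0$ with $\rad\mu\le2r$ and $\|\mu\|\le g(r)\|d\|$ such that, on the region $|x|>cr$, the function $d-\partial\mu$ is obtained from $d$ by replacing some values by zero. These include all values at points of $M_{j_0}$ within $\delta r$ of $r\theta$.

Let $\Lambda_i^\vee$ and $M_j^\vee$ be the duals of $\Lambda_i^0$ and $M_j^0$. Let $U$ be the smallest subspace containing $\theta$ that is spanned by vectors of $M_{j_0}^\vee$, and put $\Gamma=U\cap M_{j_0}^\vee$. Let $I(X_i)$ be the finite set of linear isometric embeddings $\iota\colon U\to X_i$ with $\iota\Gamma\subset\Lambda_i^\vee$, and define $I(Y_j)$ in the same way. By minimality of $U$, distinct $\kappa\in I(Y_j)$ have distinct values $\kappa\theta$.

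Let $p=p_j^\pm$ have source $X_i$. Since $p\Lambda_i^0=M_j^0$, we have $p^*M_j^\vee=\Lambda_i^\vee\cap p^*Y_j$. If $\iota\in I(X_i)$ and $\iota\theta\in p^*Y_j$, then $\iota U\subset p^*Y_j$, again by minimality. So there is $c_0<1$ such that, for all such $p$ and $\iota$,
\begin{equation}\label{dichotomy}
\text{either }\ \iota=p^*\kappa\ \text{ for a unique }\kappa\in I(Y_j),\qquad\text{or }\ |p\iota\theta|\le c_0 .
\end{equation}

For $y\in U$, consider the nonempty sets among the \textit{fibers}
\[
\{\lambda\in\Lambda_i:\iota^*\lambda=y\}\quad(\iota\in I(X_i)),\qquad
\{x\in M_j:\kappa^*x=y\}\quad(\kappa\in I(Y_j)).
\]
Subtracting $\iota y$ or $\kappa y$ turns these into translates of full lattices in $(\iota U)^\perp$ or $(\kappa U)^\perp$. The fiber indexed by $p^*\kappa$ is the entire preimage under $p$ of the fiber indexed by $\kappa$. So the fibers, with these restrictions of the maps $p_j^\pm$, form a system of smaller dimension. Call its operator $\partial_y$. For the same reason, the restriction $d_y$ of any $d\in W$ to the fibers lies in the image of $\partial_y$.

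Only finitely many systems arise as $y$ varies. Indeed, the $y$ having a nonempty fiber lie in finitely many cosets of the dual of $\Gamma$ in $U$. By rationality there is an integer $m\geq 1$ with $m\Lambda_i^\vee\subset\Lambda_i^0$ and $mM_j^\vee\subset M_j^0$ for all $i,j$. Then $m\Gamma$ has finite index in the dual of $\Gamma$, and translating $y$ by $m\Gamma$ does not change the system. The inductive hypothesis therefore holds for all these systems with a single constant $C_1$ and a single moderate $g$.

Let $\delta$ be small, and consider only those $y$ with $|y-r\theta|\le\delta r$. If $|x|\le r$ and $\kappa^*x=y$, then
\[
|x-\kappa y|^2=|x|^2-|y|^2\le2\delta r^2 .
\]
Thus $\rad d_y\le\sqrt{2\delta}\,r$. Also $|x-r\kappa\theta|\le(\delta+\sqrt{2\delta})r$, so for small $\delta$ the point $x$ determines $\kappa$, and hence $y$. In particular $\sum_y\|d_y\|\le\|d\|$.

For large $r$, induction gives $d_y=\partial_y\mu_y$ with $\mu_y\ge0$, $\rad\mu_y\le C_1\sqrt{2\delta}\,r$ and $\|\mu_y\|\le g(r)\|d_y\|$. Translate the components of all the $\mu_y$ back to $\bigsqcup\Lambda_i$, and let $\mu$ be their sum. In $\partial\mu$, the terms from the first case of \eqref{dichotomy} add up to the restriction of $d$ to the union of the fibers. The terms from the second case are supported on
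\[
|x|\le cr,\qquad c=c_0+\delta+C_1\sqrt{2\delta}.
\]
Choose $\delta$ so that $c<1$; then $\rad\mu\le2r$ as well. Finally, each point of $M_{j_0}$ within $\delta r$ of $r\theta$ lies in one of our fibers, with $\kappa$ the inclusion. This proves the claim.

\smallskip
\textit{Step 2: Shrinking the support.} Cover the unit spheres of the $Y_j$ by finitely many of the open balls with center $\theta$ and radius $\delta=\delta(\theta)$. These balls also cover the shells $c\le|x|\le1$ for some $c<1$, which we take larger than the corresponding constants from Step 1. Applying Step 1 once for each ball reduces the radius from $r$ to $cr$, provided that $r$ exceeds some $r_0\geq3$.

Let $D=\{d\in W:\rad d\le r_0\}$, a finite-dimensional space. Repeating the reduction $O(\log r)$ times, we obtain a new moderate $g$ such that every $d\in W$ with $\rad d\le r$ admits $\mu\ge0$ with
\begin{equation}\label{reduce}
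d-\partial\mu\in D,\qquad\rad\mu\le2r,\qquad\|\mu\|+\|d-\partial\mu\|\le g(r)\|d\| .
\end{equation}

\smallskip
\textit{Step 3: The bounded part.} Let $P$ be the convex cone $\{\partial\mu:\mu\ge0\}$. It suffices to prove that $D\subset P$, since we can then fix nonnegative preimages for a basis of $D$ and for its negative, and apply \eqref{reduce}.

Suppose $D\not\subset P$. Then some nonzero linear functional $\phi$ on $D$ is nonnegative on $P\cap D$. Since $W=D+P$, the extension theorem of M.~Riesz extends $\phi$ to a functional on $W$ that is nonnegative on $P$. Applying \eqref{reduce} to $d$ and to $-d$ gives
\[
|\phi(d)|=O\bigl(g(r)\|d\|\bigr)\qquad\text{whenever }\rad d\le r.
\]

For large $s$, consider the Gaussian weights
\[
\gamma_s(\lambda)=\operatorname{covol}(\Lambda_i^0)\,s^{-\dim X_i}e^{-\pi|\lambda|^2/s^2}\qquad(\lambda\in\Lambda_i).
\]
For $p=p_j^\pm$ we have $\operatorname{covol}(\Lambda_i^0)=\operatorname{covol}(M_j^0)\operatorname{covol}(\Lambda_i^0\cap\ker p)$. Poisson summation over $\Lambda_i^0\cap\ker p$ therefore gives, for some $\epsilon>0$ and uniformly in $x\in M_j$,
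\[
\sum_{p\lambda=x}\gamma_s(\lambda)=\operatorname{covol}(M_j^0)\,s^{-\dim Y_j}e^{-\pi|x|^2/s^2}\bigl(1+O(e^{-\epsilon s^2})\bigr).
\]
The main term is the same for both signs. Let $\gamma_s'$ be the restriction of $\gamma_s$ to $|\lambda|\le s^2$. The discarded mass is $O(e^{-s^2})$, so $\|\partial\gamma'_s\|=O(e^{-\epsilon s^2})$ if we take $\epsilon\leq1$. Write $1_\lambda$ for the indicator function of $\lambda$. For each fixed $\lambda$ and large $s$,
\[
0\le\gamma_s(\lambda)\,\phi(\partial1_\lambda)\le\phi(\partial\gamma_s')=O\bigl(g(s^2)e^{-\epsilon s^2}\bigr).
\]
Since $\gamma_s(\lambda)$ decays at most polynomially in $s$, this forces $\phi(\partial1_\lambda)=0$. Hence $\phi=0$, a contradiction.
\end{proof}

\section{From Local Solutions to a Balanced Multiset}\label{local-global}

Let $\cO$ be a valuation ring of $E$. We call a finitely generated $\cO$-submodule of $E^n$ \textit{balanced} if its $n$ coordinate projections have the same image in $E$.

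In characteristic zero we need a second notion. Let $R=E\otimes_\bbQ E\otimes_\bbQ\bbC$, with the involution $\overline{f\otimes g\otimes c}=g\otimes f\otimes\bar c$, and identify $E$ with the first factor. For a complex place $z$, the subring $R_z=\cO_z\otimes\cO_z\otimes\bbC$ has an evaluation map $f\otimes g\otimes c\mapsto cf(z)\overline{g(z)}$. We write $*$ for the conjugate transpose of a matrix over $R$.

Given $r$ generators of an $\cO_z$-module $S\subset E^n$, let $u_i\in E^r$ be the column of their $i$th coordinates. We call $S$ \textit{metrically balanced} if there is a Hermitian matrix $H$ over $R_z$ such that $H(z)$ is positive definite and the element $u_i^*Hu_i\in R$ does not depend on $i$.

The choice of generators does not matter. For another choice we have $u_i=Pu_i'$ and $u_i'=Qu_i$ with matrices $P,Q$ over $\cO_z$, and we can use
\[
H'=P^*HP+(1-QP)^*(1-QP).
\]
Both kinds of balance are preserved by multiplication by an element of $E^*$ and by finite sums of modules. For metric balance of a sum, use a block diagonal matrix.

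The next lemma is due to Quillen \cite{Qui68} in the scalar case and to Catlin and D'Angelo \cite{CD97} for matrices. We include a short proof by the method of Reznick \cite{Rez95}.

\begin{lemma}\label{quillen}
Let $H(x)$ be a Hermitian matrix of polynomials of bidegree $(d,d)$ in $x,\bar x\in\bbC^m$, positive definite for $x\ne0$. For large $k$,
\[
|x|^{2(k-d)}H(x)=\sum_{|\gamma|=|\gamma'|=k}\bar x^\gamma x^{\gamma'}G_{\gamma\gamma'},
\]
where the block matrix $(G_{\gamma\gamma'})$ is Hermitian and positive definite.
\end{lemma}
\begin{proof}
On the unit sphere, define $B_kf(x)=c_k\int|\langle x,\xi\rangle|^{2k}f(\xi)\,d\xi$, with $c_k$ chosen so that $B_k1=1$. This operator commutes with the unitary group, whose representation on $L^2$ of the sphere is multiplicity free. So $B_k$ preserves the finite-dimensional space of polynomials of bidegree $(d,d)$. It tends to the identity there, because its kernel concentrates on the diagonal of projective space. For large $k$ we thus have $H=B_kH_k$, with $H_k$ positive definite on the sphere. Expanding the kernel gives
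\[
G_{\gamma\gamma'}=c_k\binom k\gamma\binom k{\gamma'}\int\xi^\gamma\bar\xi^{\gamma'}H_k(\xi)\,d\xi,
\]
and this block matrix is positive definite.
\end{proof}

\begin{prop}\label{global}
Let $\cU\subset a^\perp$ be a finite set containing a nonzero vector. Suppose that the $\cO$-span of $\cU$ is balanced for every valuation ring $\cO$ of $E$. In characteristic zero, suppose also that its $\cO_z$-span is metrically balanced for every complex place $z$. Then there is a balanced multiset for $a$.
\end{prop}
\begin{proof}
\textit{Step 1: Equal coordinate groups.} Let $N_i\subset E$ be the additive group generated by the $i$th coordinates of $\cU$, and let $N=\sum N_i$. If $0\ne x\in N$, then $N_i/x$ generates the unit ideal of the ring generated by $N/x$. Otherwise Chevalley's theorem would give a valuation ring with $N_i/x\subset\fm_\cO$, although $x\in N\cO=N_i\cO$. Hence $x^{k+1}\in N_iN^k$ for large $k$. Applying this to a finite set of generators of $N$, we find that
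\[
N^{k+1}=N_iN^k\qquad\text{for all $i$ and all large $k$.}
\]
Replace $\cU$ by its products with a finite set of generators of $N^k$. This multiplies each $\cO$-span by a scalar, so the hypotheses persist, and now $N_1=\dots=N_n$.

In positive characteristic, the additive group generated by $\cU$ is finite, and its coordinate projections are homomorphisms onto the same group. Its nonzero elements therefore form a balanced multiset. From now on the characteristic is zero, and $u_i$ is the column of $i$th coordinates of $\cU$.

\smallskip
\textit{Step 2: A global Hermitian form.} For each $z$, choose a matrix $H_z$ as in the definition of metric balance. It is a polynomial in finitely many elements of $\cO_z$ and their images under the involution. On a neighborhood of $z$ these elements stay finite and $H_z$ stays positive definite. Choose finitely many such neighborhoods covering all complex places, and let $f_1,\dots,f_s$ be all the elements involved. Let $b\in E^m$, with $m=2^s$, be the tuple of products $b_I=\prod_{i\in I}f_i$ for $I\subset[s]$.

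Call a Hermitian matrix $H(x)$ of polynomials of some bidegree $(d,d)$ \textit{good} if $u_i^*H(b)u_i\in R$ does not depend on $i$. We claim that at each nonzero $x_0\in\bbC^m$, some good matrix is positive definite.

If a rational form $q$ vanishes at $b$ but not at $x_0$, take $|q(x)|^2$ times the identity. If there is no such form, Chevalley's theorem shows that the projective point $x_0$ is the value of $b$ at some complex place $y$. Put $I=\{i:f_i\notin\cO_y\}$. Then $b_I$ generates $b\,\cO_y$, and $f_i=b_{I\cup\{i\}}/b_I$ for $i\notin I$. One of the chosen $H_z$ is thus a Hermitian polynomial in $b/b_I$ and $\bar b/\bar b_I$ that is positive definite at $y$. Homogenizing it proves the claim.

The functions $H(x)/|x|^{2d}$ on $\bbP^{m-1}(\bbC)$, with $H$ good, form a module over the algebra of real functions $q(x,\bar x)/|x|^{2d}$ with $q$ of bidegree $(d,d)$. By the Stone--Weierstrass theorem, this algebra is dense in the continuous real functions. Approximating a partition of unity, we obtain a good $H$ that is positive definite at every $x\neq0$.

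Apply Lemma \ref{quillen} and substitute $x=b$. List the vectors $b^\gamma u$, for $|\gamma|=k$ and $u\in\cU$, as $v^1,\dots,v^\ell\in a^\perp$. We obtain a positive definite Hermitian complex matrix $G$ such that
\begin{equation}\label{covariance}
\sum_{\rho,\sigma}v_i^\sigma\otimes v_i^\rho\otimes G_{\rho\sigma}\quad\text{does not depend on }i .
\end{equation}
This is a system of homogeneous linear equations in $G$ with rational coefficients. Taking the real part and then a nearby rational solution, we may assume that $G$ is rational, symmetric and positive definite.

\smallskip
\textit{Step 3: The multiset.} By Step 1, the maps $\pi_i\colon\bbZ^\ell\to E$, $\lambda\mapsto\sum_\rho\lambda_\rho v_i^\rho$, all have the same image $M$. In a basis of $M$, condition \eqref{covariance} says that $G_0=\pi_iG\pi_i^{\mathsf T}$ does not depend on $i$. Give $\bbZ^\ell$ and $M$ the inner products $G^{-1}$ and $G_0^{-1}$. The adjoint of $\pi_i$ is then $G\pi_i^{\mathsf T}G_0^{-1}$, which is a right inverse of $\pi_i$. So we have a system with the single source lattice $\bbZ^\ell$, and with $M_j=M$, $p_j^+=\pi_j$ and $p_j^-=\pi_1$ for $2\le j\le n$.

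Choose $\lambda_0$ with $(\pi_i\lambda_0)_i\ne0$, and apply Proposition \ref{lattice} to $-\partial1_{\lambda_0}$. Adding $1_{\lambda_0}$ to the result gives a finitely supported $\mu\ge0$ with $\partial\mu=0$ and $\mu(\lambda_0)>0$. The equations $\partial\mu=0$ have integer coefficients, so we may take $\mu$ to be integer valued, with the same support. The nonzero vectors $(\pi_i\lambda)_i\in a^\perp$, with multiplicities $\mu(\lambda)$, form a balanced multiset.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

Assume throughout this section that $a$ satisfies (N). We must produce a set $\cU$ for Proposition \ref{global}. The natural local module is
\[
S_0(\cO)=\cO^n\cap a^\perp .
\]
At tight places we will replace it by smaller modules, in which the coordinates indexed by $T$ are nearly proportional to $w$. For a pattern $w$ with $T\ne[n]$, put
\begin{gather*}
L_w(\cO)=\cO w+\sum_{l\notin T}\cO e_l+\sum_{i\in T}a_i^{-1}(J_w\cO)e_i,\qquad S_w(\cO)=L_w(\cO)\cap a^\perp,\\
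F_w=\{b/a_i: b\text{ an entry of }J_w,\ i\in T\}.
\end{gather*}
We also set $L_0(\cO)=\cO^n$ and $F_0=\emptyset$. Note that $S_{e_j}(\cO)=S_0(\cO)$ when $a_j$ generates $a\cO$. In positive characteristic only $w=0$ is used.

Let $U_T$ be the open set of complex places at which $a_l/a_i$ is finite for all $i\in T$ and $l\notin T$. A place that is not strict for $e_j$ lies in $U_{\{j\}}$. If $z\in U_T$ is tight for $w$ with successor $w'$, then $T'$ dominates at $\cO_z$. In particular, $z$ lies in $U_{T'}$ and is $T'$-equivalent to itself.

\subsection{The Local Modules}

\begin{lemma}\label{modules}
Let $w$ be zero or a pattern with $T\ne[n]$.
\begin{enumerate}
\item The module $(a\cO)S_w(\cO)$ is spanned by a finite subset of $a^\perp$ that does not depend on $\cO$.
\item If $F_w\subset\fm_\cO$, then every coordinate projection of $S_w(\cO)$ has image $\cO$.
\item If a pattern $w'$ with $T'\ne[n]$ extends $w$, then
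\[
S_{w'}(\cO)\subset(\cO+F_{w'}\cO)S_w(\cO).
\]
\item If $w\neq0$ and $z\in U_T$ is tight for $w$, with successor $w'$ and $T'\ne[n]$, then $F_{w'}\subset\fm_z$ and $(F_{w'}\cO_z)S_w(\cO_z)\subset S_{w'}(\cO_z)$.
\end{enumerate}
\end{lemma}
\begin{proof}
First let $w=0$. If $a_j$ generates $a\cO$, the vectors $e_l-(a_l/a_j)e_j$ span $S_0$. So the vectors $a_ie_l-a_le_i$, for all $i$ and $l$, span $(a\cO)S_0$. Part (2) follows from Lemma \ref{valuations}.

Now let $w\ne0$. We claim that $S_w$ is spanned by the vectors
\begin{equation}\label{generators}
q_i(x)=x-\frac{x\cdot a}{a_i}e_i,\qquad i\in T,\quad x\in\{w\}\cup\{e_l:l\notin T\}.
\end{equation}
They lie in $S_w$. For fixed $i_0\in T$, the projection $q_{i_0}$ onto $a^\perp$ sends the generators $x$ and $(x\cdot a)a_i^{-1}e_i$ of $L_w$ to $q_{i_0}(x)$ and $q_{i_0}(x)-q_i(x)$. This proves the claim, and hence (1). If $F_w\subset\fm_\cO$, then each vector \eqref{generators} is integral and congruent to $x$, which gives (2).

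For (3), note that $w'\in L_w$ and $e_l\in L_w$ for $l\notin T$, and that $J_{w'}\cO\subset J_w\cO$ when $w\ne0$. So all generators of $L_{w'}$ lie in $L_w$, except possibly those in $a_i^{-1}(J_{w'}\cO)e_i$ for $i\in T'\setminus T$. These lie in $(F_{w'}\cO)L_w$.

For (4), scale $a$ so that $J_w\cO_z=\cO_z$. Then $a_i$ is a unit for $i\in T'\setminus T$, and $a_i^{-1}\in\cO_z$ for $i\in T$. Also $J_{w'}\cO_z=\rho\cO_z$ for some $\rho\in\fm_z$. Hence $F_{w'}\cO_z=\rho\cO_z$. The module $L_{w'}$ contains $\rho e_l$ for $l\notin T$ and $\rho a_i^{-1}e_i$ for $i\in T$. It also contains $\rho w=\rho w'-\sum_{l\notin T}\rho w'_le_l$. So $\rho L_w\subset L_{w'}$.
\end{proof}

\begin{lemma}\label{metric}
Let $z$ be a complex place.
\begin{enumerate}
\item If $z$ is strict for every $e_j$, then $S_0(\cO_z)$ is metrically balanced.
\item If $z$ is strict for a pattern $w$ and $F_w\subset\fm_z$, then $S_w(\cO_z)$ is metrically balanced.
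\end{enumerate}
\end{lemma}
\begin{proof}
Let $\mathcal A$ be the localization of $R_z$ at the kernel of evaluation. It is enough to find $H$ over $\mathcal A$, satisfying the required identities in $\mathcal A$. Multiplying by $c\bar c$, for a suitable $c\in R_z$ with $c(z)\ne0$, then gives a solution over $R_z$.

The elements of $\mathcal A$ fixed by the involution form a local ring $\mathcal A^+$ with residue field $\bbR$, and the Hermitian matrices form a free $\mathcal A^+$-module. If a system of linear equations over $\mathcal A^+$ has linearly independent left sides at $z$, then every solution at $z$ lifts, by Cramer's rule. In each case we give such a system and a positive definite solution at $z$. Write $\langle u,v\rangle=v^*Hu$.

(1) Scale $a$ so that $a\in\cO_z^n$ and some $a_j=1$, and put $\alpha_l=a_l(z)$. For the generators $e_l-a_le_j$ $(l\ne j)$, the columns $u_l$ $(l\ne j)$ form the standard basis, and $u_j=-\sum_{l\ne j}a_lu_l$. Impose $\langle u_i,u_i\rangle=1$ for all $i$. Strictness forces at least two of the $\alpha_l$ with $l\ne j$ to be nonzero, so these equations are independent at $z$.

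With $l$ running over $[n]\setminus\{j\}$, as the $v_l$ vary over unit vectors in a plane, the length of $\sum\alpha_lv_l$ takes both of the values
\[
\sum|\alpha_l|>1\qquad\text{and}\qquad\max\Bigl(0,\ 2\max|\alpha_l|-\sum|\alpha_l|\Bigr)<1 .
\]
Perturb the two Gram matrices to positive definite ones with unit diagonal. A convex combination of these solves the equations at $z$.

(2) Scale $a$ so that $J_w\cO_z=\cO_z$. Put $\beta=(w\cdot a)(z)$ and $\alpha_l=a_l(z)$ for $l\notin T$, and put $\epsilon_i=(w_ia_i)^{-1}\in\fm_z$ for $i\in T$. The elements of $S_w$ are the vectors with coordinates
\[
u_i=w_i(\xi+\epsilon_i\eta_i)\quad(i\in T),\qquad u_l=\zeta_l\quad(l\notin T),
\]
where $\xi,\eta_i,\zeta_l\in\cO_z$ satisfy $(w\cdot a)\xi+\sum\eta_i+\sum a_l\zeta_l=0$. Use this relation to eliminate one $\eta_{i_0}$. The remaining parameters are free and give generators of $S_w$. The associated columns $u_i$ and $u_l$ are given by the same formulas, with the free parameters now read as standard basis vectors. Impose
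\begin{equation}\label{local-equations}
\langle\xi,\xi\rangle=1,\qquad\langle\zeta_l,\zeta_l\rangle=1,\qquad\langle\eta_i,\xi\rangle+\tfrac12\bar\epsilon_i\langle\eta_i,\eta_i\rangle=0
\end{equation}
for all $l\notin T$ and $i\in T$. In $\mathcal A$ we have $w_i\bar w_i=1$, because this element is a root of unity with residue $1$. Expanding $\langle\xi+\epsilon_i\eta_i,\xi+\epsilon_i\eta_i\rangle$, we see that \eqref{local-equations} implies $\langle u_i,u_i\rangle=1$ for all $i\in[n]$.

At $z$, the last group of equations is equivalent to
\[
\langle\eta_i,\xi\rangle=0\quad(i\ne i_0),\qquad\beta\langle\xi,\xi\rangle+\sum\alpha_l\langle\zeta_l,\xi\rangle=0 .
\]
Some $\alpha_l$ is nonzero, so the real and imaginary parts of these equations, together with the diagonal equations, are independent. By strictness there are $\kappa_l\in\bbC$ with $|\kappa_l|<1$ and $\beta+\sum\alpha_l\kappa_l=0$. We get a positive definite solution by declaring $\xi$, the $\eta_i$ with $i\ne i_0$, and the vectors $(\zeta_l-\kappa_l\xi)/\sqrt{1-|\kappa_l|^2}$ to be orthonormal.
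\end{proof}

\subsection{A Compactness Argument}

In this subsection the characteristic is zero, and we assume that $w\cdot a\ne0$ for every pattern of full support. So no place is admissible for such a pattern.

A \textit{node} is a pair $(w,F)$, where $w$ is a pattern with $T\ne[n]$ and $F\supset F_w$ is a finite subset of $E$, such that every place in the compact set
\[
Z(F)=\{z:F\subset\fm_z\}\subset U_T
\]
is $w$-admissible. For a pattern $w$ and $z\in U_T$, we say that a node $(w',F')$ \textit{serves} $(w,z)$ if $z$ is tight for $w$ with successor $w'$, and $F'\cO_z=F_{w'}\cO_z$.

\begin{lemma}\label{compact}
Let $w$ be a pattern with $T\ne[n]$, and let $\Omega_w$ be the set of $w$-admissible places in $U_T$. Then $\Omega_w$ is open. Moreover, each $z\in\Omega_w$ has a neighborhood $B\subset\Omega_w$ and a finite set $\cN$ of nodes such that, for every $y\in B$, either $y$ is strict for $w$ or a member of $\cN$ serves $(w,y)$.
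\end{lemma}
\begin{proof}
We first check that if a node $(w',F')$ serves $(w,y)$, then $y\in\Omega_w$. By Lemma \ref{modules}(4), $y$ lies in $Z(F')$, so it is $w'$-admissible. This implies $w'\cdot a\in\sum_{l\notin T'}a_l\cO_y$. Hence $F'\cO_y$ is generated by the $a_l/a_i$ with $i\in T'$ and $l\notin T'$. If $y'$ is $T'$-equivalent to $y$ by way of $\cO$, it follows that $F'\subset\fm_\cO\subset\fm_{y'}$. So $y'$ is $w'$-admissible, as required.

It is therefore enough to find a neighborhood $B\subset U_T$ and a set $\cN$ with the last property in the statement. We use downward induction on $|T|$. Strictness is an open condition, so assume that $z$ is tight with successor $w'$. Then $z$ is $w'$-admissible. Hence $T'\ne[n]$, and as above $F_{w'}\cO_z=\rho\cO_z$, where $\rho=a_l/a_i\in\fm_z$ for some $i\in T'$ and $l\notin T'$.

The radical $\fp$ of $\rho\cO_z$ is prime. The localization $\cO=(\cO_z)_\fp$ is a valuation ring with maximal ideal $\fp$, and $T'$ dominates at $\cO$. Any place $y$ with $\fp\subset\fm_y$ satisfies $\cO_y\subset\cO$, so it is $T'$-equivalent to $z$ and lies in $\Omega_{w'}$. This set is open by induction. By compactness, $Z(F')\subset\Omega_{w'}$ for some finite $F'\subset\fp$. Replace the elements of $F'$ by powers lying in $\rho\cO_z$, and adjoin $F_{w'}$. Then $(w',F')$ is a node and $F'\subset\rho\cO_z$.

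Take $B'$ and $\cN'$ for $(w',z)$ from the inductive hypothesis, and put $\cN=\cN'\cup\{(w',F')\}$. Let $B$ consist of the $y\in B'\cap U_T$ such that $F'\subset\rho\cO_y$ and such that $a_l$ generates $J_w\cO_y$ for every $l\in T'\setminus T$. This is a neighborhood of $z$.

For $y\in B$, let $(\beta:(\alpha_l))$ be the value of $J_w$ at $y$, and put $\beta'=\beta+\sum_{l\in T'\setminus T}w_l'(y)\alpha_l$. Since $y$ is $w'$-admissible, we have $|\beta'|\le\sum_{l\notin T'}|\alpha_l|$, where both sides may be zero. Thus
\[
|\beta|\le|\beta'|+\sum_{l\in T'\setminus T}|\alpha_l|\le\sum_{l\notin T}|\alpha_l| .
\]
Suppose that $y$ is not strict for $w$, so that both inequalities are equalities. If $\alpha_l=0$ for all $l\notin T'$, then $\beta'=0$, and $(w',F')$ serves $(w,y)$. Otherwise $(\beta':(\alpha_l)_{l\notin T'})$ is the value of $J_{w'}$ at $y$, and $y$ is not strict for $w'$. So some $(w'',F'')\in\cN'$ serves $(w',y)$. The pattern $w''$ has support $T\cup\{l:\alpha_l\ne0\}$ and satisfies $\beta+\sum_{l\notin T}w''_l(y)\alpha_l=0$. Hence the same node serves $(w,y)$.
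\end{proof}

\subsection{Assembling the Modules}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{equiv}, it suffices to prove the statement about balanced multisets.

($\Rightarrow$): This is Lemma \ref{necessary}.

($\Leftarrow$): In positive characteristic, apply Proposition \ref{global} to the finite set given by Lemma \ref{modules}(1) for $w=0$. Its spans are balanced by Lemma \ref{modules}(2).

Now let the characteristic be zero. If $w\cdot a=0$ for a vector $w$ of $m$th roots of unity, then the vectors $\zeta w$ with $\zeta^m=1$ form a balanced multiset. So we may assume that there is no such relation, and Lemma \ref{compact} applies.

We construct a rooted tree whose vertices $v$ carry labels $(w(v),F(v))$. The root has label $(0,\emptyset)$. For each $j$, the places that are not strict for $e_j$ form a compact subset of $\Omega_{e_j}$. By Lemma \ref{compact}, finitely many nodes serve all the resulting pairs $(e_j,z)$. These label the children of the root. Similarly, for a vertex labeled by a node $(w,F)$, choose finitely many nodes serving all pairs $(w,z)$ with $z\in Z(F)$ not strict for $w$. These label its children. We keep only nodes that serve some pair, so the pattern of a child properly extends that of its parent. The tree is therefore finite.

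For a valuation ring $\cO$, define
\[
Q_v(\cO)=\Bigl(\prod_u F(u)\cO\Bigr)^{-1}S_{w(v)}(\cO),\qquad Q(\cO)=\sum_vQ_v(\cO),
\]
where $u$ runs over the non-root vertices on the path from the root to $v$, including $v$. Multiply $Q(\cO)$ by $a\cO$ and by the ideals $F(u)\cO$ for all non-root vertices $u$ of the tree. By Lemma \ref{modules}(1), the result is the span of a finite set $\cU\subset a^\perp$ that does not depend on $\cO$. It is nonzero and is a scalar multiple of $Q(\cO)$. By Proposition \ref{global}, it remains to show that each $Q(\cO)$ is balanced and each $Q(\cO_z)$ is metrically balanced.

Call $v$ \textit{active} at $\cO$ if $F(v)\subset\fm_\cO$. The root is always active. If $v$ is inactive, then $F(v)\cO\supset\cO+F_{w(v)}\cO$, so by Lemma \ref{modules}(3), $Q_v$ is contained in the module of its parent. Hence $Q(\cO)$ is the sum of the $Q_v(\cO)$ over active $v$. Each of these is balanced by Lemma \ref{modules}(2), and so $Q(\cO)$ is balanced.

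Finally, let $\cO=\cO_z$. Call an active vertex $v$ \textit{strict} if $z$ is strict for $w(v)$; for the root, we require that $z$ be strict for every $e_j$. Suppose that $v$ is active but not strict. Then some child $v'$ serves $(w(v),z)$. (If $v$ is the root, a child serves some $(e_j,z)$ with $z\in U_{\{j\}}$, and $S_0(\cO_z)=S_{e_j}(\cO_z)$.) We have $F(v')\cO_z=F_{w(v')}\cO_z$, so Lemma \ref{modules}(4) shows that $v'$ is active and that $Q_v\subset Q_{v'}$. Repeating this, we reach a strict vertex. Hence $Q(\cO_z)$ is the sum of the $Q_v(\cO_z)$ over strict active $v$. Each of these is metrically balanced by Lemma \ref{metric}, and so is their sum.
\end{proof}

\section{Special Cases in Characteristic Zero}\label{cases}

In this section $K$ is a Hilbertian field of characteristic zero. When equality never occurs, the criterion involves no recursion.

\begin{cor}\label{strict}
Suppose that $a$ satisfies \textup{(N)}. Suppose also that $|x_j|<\sum_{l\ne j}|x_l|$ for all $j$ at every common zero $x\in\bbP^{n-1}(\bbC)$ of the rational forms vanishing at $a$. Then $a$ is a Smyth tuple.
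\end{cor}
\begin{proof}
The value of $a$ at any complex place is such a zero, so every place is strict for every $e_j$.
\end{proof}

If $K$ is a number field, every complex place of $E$ is an embedding, and every successor has full support. Theorem \ref{main} then says that a tuple with no relation among roots of unity is a Smyth tuple exactly when it satisfies (N) and the strict form of (A). This is \cite[Conj.~10.1]{HY21}.

For triples of transcendental ratio, the recursion always comes into play, since a plane curve meets the coordinate lines. The theorem takes the following form.

\begin{cor}\label{curves}
Let $f\in\bbZ[x_1,x_2,x_3]$ be an irreducible form of positive degree, having no factor $w\cdot x$ over $\bbC$ with $w\in\mu_\infty^3$. Then $f$ divides $\det(x_1P_1+x_2P_2+x_3P_3)$ for some permutation matrices $P_i$ if and only if the following hold.
\begin{enumerate}
\item $f(e_j)=\pm1$ for each $j$.
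\item At every complex zero of $f$ with $x_1x_2x_3\ne0$, the numbers $|x_1|,|x_2|,|x_3|$ satisfy the strict triangle inequalities.
\item For $\{i,j,l\}=\{1,2,3\}$ and every branch of the curve $f=0$ at a point with $x_l=0$, there is a root of unity $\omega$ such that $(x_j+\omega x_i)/x_l$ tends along the branch to a limit of absolute value less than $1$.
\end{enumerate}
\end{cor}
\begin{proof}
The determinant takes the value $\pm1$ at each $e_j$, so (1) is necessary by Gauss's lemma. Assume (1), and let $a=(1,a_2,a_3)$ be the generic point of the curve. Then $f$ divides the determinant exactly when $\sum a_iP_i$ is singular. Condition (N) follows from (1) and $f(a)=0$.

The values of $a$ at complex places are the complex points of the curve. The places above a point with $x_l=0$ are the extensions to $E$ of the places given by its branches. No pattern of full support annihilates $a$. So at a point with $x_1x_2x_3\ne0$, admissibility means (2). At a point with $x_l=0$, the place must be tight for $e_j$, with a successor $w'=e_j+\omega e_i$, and it must be strict for $w'$. This gives (3).

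Conversely, assume (3), and let $z$ lie above a point with $x_l=0$. Then $z$ is strict for $e_l$, and for $j\neq l$ it is tight for $e_j$, with a successor $w'=e_j+\omega e_i$ satisfying $(w'\cdot a)/a_l\in\cO_z$. If $y$ is $\{i,j\}$-equivalent to $z$, then $a_l/a_i$ and $a_j/a_i+\omega$ both lie in $\fm_y$. The root of unity in (3) for the branch of $y$ is therefore $\omega(y)$, so $y$ is strict for $w'$. Thus $z$ is $e_j$-admissible.
\end{proof}

We end with three examples in one variable.

\begin{example}
The tuple $a=(1,t,t+1,t-1)$ is a Smyth tuple over $\bbQ(t)$. The relations $a_3=a_1+a_2$ and $a_4=a_2-a_1$ give (N). They also show that all triangle inequalities are strict, except the one for $e_3$ at $t=1$ and the one for $e_4$ at $t=-1$. These places are tight, with successors $(-1,-1,1,0)$ and $(1,-1,0,1)$. Both successors annihilate $a$, so every place is strict for them.

This tuple does not come from a relation among roots of unity. Such a relation would give $|w_3-w_4|=|w_3+w_4|=1$, contradicting the parallelogram law.
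\end{example}

\begin{example}
Let $a=(1,t^2,t^2,(1-t)^2,(1-t)^2)$. It satisfies (N) over any field $k(t)$, so it is a Smyth tuple over every $\bbF_q(t)$. For complex $t$,
\[
2|t|^2+2|1-t|^2=1+|2t-1|^2,
\]
so $a$ satisfies (A) strictly at every archimedean absolute value of $\bbQ(t)$. However, a place with $t=\frac12$ is tight for $e_1$, and its successor $w'=(1,-1,-1,-1,-1)$ has $w'\cdot a=-(2t-1)^2\ne0$. So $a$ is not a Smyth tuple over $\bbQ(t)$.
\end{example}

\begin{example}
The passage to equivalent places in Definition \ref{admissible} cannot be omitted. Let $s^2=2$, and over $\bbQ(s)(t)$ take
\[
a=\bigl(1,\ 1,\ s,\ (s-1)t-2-s,\ t,\ t^2,\ t^2,\ t^2\bigr).
\]
This tuple satisfies (N). Its triangle inequalities are strict at all complex places, except for the one for $e_4$ when $t=0$ and $s=\sqrt2$. There the successor is $w'=e_1+e_2+e_3+e_4$, with $w'\cdot a=(s-1)t$. The value of $J_{w'}$ at $t=0$ is $(s-1:1:0:0:0)$, so this place is itself strict for $w'$. But a place with $t=0$ and $s=-\sqrt2$ has the same valuation ring, and there $|s-1|>1$. Hence $a$ is not a Smyth tuple.
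\end{example}

\end{document}
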